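\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\nobreak}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\RR}{RR}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The stable rank of homeomorphism $C^*$-algebras}
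\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the stable rank of the $C^*$-algebra of an arbitrary homeomorphism of a finite-dimensional compact metrizable space. It is one exactly when an extension condition in $K$-theory holds, and otherwise it is given by the dimensions of the sets of periodic points. We also compute the real rank when there is a periodic point, and show that it is at most one when there is none.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The aim of this paper is to determine the stable rank of $C(X)\rtimes_\sigma\Z$, where $\sigma$ is a homeomorphism of a compact metrizable space $X$ of finite covering dimension. No assumption is made on the dynamics.

When M. A. Rieffel introduced the stable rank in \cite{Ri}, he proved the inequality $\sr(A\rtimes\Z)\leq\sr(A)+1$. It bounds the stable rank of our algebra by $\lfloor\dim X/2\rfloor+2$, and leaves the problem of finding the exact value. This problem has been studied mainly in two situations. For minimal homeomorphisms the value is one. This was shown by I. F. Putnam for the Cantor set \cite{Pu}, follows from \cite{TW,Ro} for finite-dimensional spaces, and was proved in general by M. Alboiu and J. Lutley \cite{AL}. For zero-dimensional spaces the value is one or two, and Y. T. Poon found that two minimal sets can force it to be two \cite{Po} (see also \cite{BNS,He}). Formulae which allow higher values are known for certain algebras of type I, for example liminal algebras \cite{Br,Ni} and many crossed products by compact groups \cite{AK}. A homeomorphism $C^*$-algebra is in general neither simple nor of type I, and we know of no earlier formula which covers it.

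We prove that the stable rank is one if and only if the restriction map
\[
K_1(C(X)\rtimes\Z)\to K_1(C(Y)\rtimes\Z)
\]
is surjective for every closed invariant subset $Y$ of $X$, and that in all other cases
\[
\sr(C(X)\rtimes_\sigma\Z)
=\max\bigg\{2,\ 1+\max_{p\geq1}
\bigg\lceil\frac{\dim\Fix(\sigma^p)}{2p}\bigg\rceil\bigg\}
\]
(Theorem \ref{main}). The first condition can be stated without operator algebras, because $K_1(C(Y)\rtimes\Z)$ is naturally the $K^0$-group of the mapping torus of $Y$ \cite{Pa}. There is a similar formula for the real rank of \cite{BP}, valid whenever $\sigma$ has a periodic point (Theorem \ref{mainRR}). When there is no periodic point we show that the real rank is zero or one, but we do not decide between these two values.

In Section 1, we obtain lower bounds from finite orbits. In Section 2, we show that a tuple of Laurent polynomials which is not unimodular gives a solvable system of difference equations on a single orbit, and we estimate the dimension of the set of solvable systems. In Section 3, we combine this with general position to get the upper bounds (Theorem \ref{upper}). These three sections work for actions of $\Z^k$. Perturbing functions independently along a piece of an orbit is the method of the embedding theorems of Jaworski and Takens, where the numbers $\dim\Fix(\sigma^p)/p$ also appear (see \cite{Ta,Gu}). In Section 4, we characterize stable rank one for inductive limits of recursive subhomogeneous algebras of bounded dimension, which need not be simple (Theorem \ref{ASH}). The use of large matrices over spaces of small dimension goes back to the simple case \cite{DNNP,Ph2}. In the last section, we apply this by cutting orbits in the manner of \cite{Pu}, and prove the two formulae.

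We write $\T$ for the unit circle, $\M_n$ for the algebra of $n\times n$ matrices and $\K$ for the compact operators. Ideals are closed and two-sided, and $B^+$ is the algebra $B$ with a new unit adjoined. The symbol $\dim$ means covering dimension, with $\dim\emptyset=-1$. We use the basic facts of dimension theory in \cite{En}, and those on the dimension of semialgebraic sets in \cite{BCR}.

\section{Ranks and finite orbits}

In this section, we fix the setting and give the lower bounds.

\begin{definition}
Let $B$ be a unital $C^*$-algebra. A tuple $(a_1,\ldots,a_m)$ in $B$ is {\em unimodular} if $\sum_ia_i^*a_i$ is invertible. The {\em stable rank} $\sr(B)$ is the least $m$ for which the unimodular tuples are dense in $B^m$. The {\em real rank} $\RR(B)$ is the least $m-1$ for which the unimodular self-adjoint $m$-tuples are dense in the set of all self-adjoint $m$-tuples. For a non-unital algebra one uses $B^+$.
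\end{definition}

Neither rank increases on passing to a quotient. For a non-empty compact metrizable space $Z$, we have
\begin{equation}\label{homog}
\begin{aligned}
\sr(C(Z)\otimes\M_p)&=\bigg\lceil\frac{\lfloor\dim Z/2\rfloor}{p}\bigg\rceil+1,\\
\RR(C(Z)\otimes\M_p)&=\bigg\lceil\frac{\dim Z}{2p-1}\bigg\rceil
\end{aligned}
\end{equation}
by \cite{Ri} and \cite{BE}.

Until the end of Section 3, we fix an action $g\mapsto\sigma^g$ of $\Gamma=\Z^k$ $(k\geq1)$ on a non-empty compact metrizable space $X$ with $d=\dim X<\infty$. We set $A=C(X)\rtimes\Gamma$. Its canonical unitaries $u^g$ satisfy $u^gfu^{-g}=f\circ\sigma^{-g}$. For a subgroup $H$ of $\Gamma$, let $X_H$ be the set of points whose stabilizer is $H$. For $p\geq1$, let $X_p$ be the set of points whose orbit has exactly $p$ elements. For a finite subset $D$ of $\Gamma/H$, let $X(H,D)$ be the set of points $x$ fixed by $H$ such that the points $\sigma^q(x)$ $(q\in D)$ are distinct. We have $X_H\subset X(H,D)$, with equality when $D=\Gamma/H$.

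\begin{lemma}\label{cover}
The set $X(H,D)$ is a union of countably many compact sets $K$ for which the sets $\sigma^q(K)$ $(q\in D)$ are mutually disjoint.
\end{lemma}

\begin{proof}
Each point of $X(H,D)$ has such a neighborhood in the closed set of points fixed by $H$, and $X$ is second countable.
\end{proof}

\begin{definition}
We set
\[
s(\sigma)=\max_p\bigg\lceil\frac{\lfloor(\dim X_p+k)/2\rfloor}{p}\bigg\rceil+1,
\qquad
r(\sigma)=\max_p\bigg\lceil\frac{\dim X_p+k}{2p-1}\bigg\rceil,
\]
where $p$ runs over the integers with $X_p\neq\emptyset$. If there is no finite orbit, we set $s(\sigma)=1$ and $r(\sigma)=0$.
\end{definition}

Thus for $X_p\neq\emptyset$ we have
\begin{equation}\label{ineq}
\dim X_p+k\leq
\begin{cases}
2(m-1)p+1&\text{if }s(\sigma)\leq m,\\
(m-1)(2p-1)&\text{if }r(\sigma)\leq m-1.
\end{cases}
\end{equation}

\begin{proposition}\label{lower}
We have $\sr(A)\geq s(\sigma)$ and $\RR(A)\geq r(\sigma)$.
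\end{proposition}

\begin{proof}
Suppose $X_p\neq\emptyset$. By Lemma \ref{cover} and the countable sum theorem, there are a subgroup $H$ of index $p$ and a compact set $K\subset X_H$ with $\dim K=\dim X_p$ whose $p$ translates are disjoint. Their union $Y$ is closed and invariant. Since $H\cong\Z^k$, the quotient $C(Y)\rtimes\Gamma$ of $A$ is isomorphic to
\[
C(K)\otimes\big(C(\Gamma/H)\rtimes\Gamma\big)\cong C(K\times\T^k)\otimes\M_p.
\]
As $\dim(K\times\T^k)=\dim K+k$, the assertion follows from \eqref{homog}.
\end{proof}

\section{Difference equations on orbits}

In this section, we reduce unimodularity to countably many conditions, each of which involves only a finite piece of an orbit. Fix an integer $w\geq2$, and set
\[
S=\{s\in\Z^k\mid |s_1|+\cdots+|s_k|\leq w\}.
\]
For $z\in\T^k$ and $s\in\Z^k$, we write $z^s=z_1^{s_1}\cdots z_k^{s_k}$.

\begin{proposition}\label{solution}
Let $a_i=\sum_{s\in S}f_{i,s}u^s$ with $f_{i,s}\in C(X)$, and suppose that $(a_1,\ldots,a_m)$ is not unimodular. Then there exist a subgroup $H$, points $x\in X_H$ and $z\in\T^k$, and a function $\xi\colon\Gamma/H\to\C$ with $\xi(0)=1$ such that
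\[
\sum_{s\in S}f_{i,s}(\sigma^q(x))\,z^s\,\xi(q-s)=0
\qquad(q\in\Gamma/H,\ 1\leq i\leq m).
\]
\end{proposition}

\begin{proof}
Some pure state vanishes on $\sum_ia_i^*a_i$. Hence there are an irreducible representation $\pi$ and a unit vector $\Omega$ with $\pi(a_i)\Omega=0$ for all $i$. Let $P$ be the spectral measure of $\pi|_{C(X)}$. The sets $X_H$ form a countable partition of $X$ into invariant Borel sets. Each $P(X_H)$ commutes with $\pi(A)$, so $P(X_H)=1$ for one subgroup $H$. For $h\in H$, the unitary $\pi(u^h)$ then commutes with $\pi(A)$. Characters of $H$ extend to $\Gamma$, so there is $z\in\T^k$ with $\pi(u^h)=z^h$ for all $h\in H$.

Define complex measures on $X$ by $\mu_g(F)=\langle P(F)\pi(u^g)\Omega,\Omega\rangle$, the inner product being linear in the first variable. If $\mu_0(F)=0$, then $P(F)\Omega=0$ and hence $\mu_g(F)=0$. Thus $\mu_g$ has a density $\rho_g$ with respect to the probability measure $\mu_0$. For every $f\in C(X)$ we have
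\[
0=\langle\pi(fu^{-g}a_i)\Omega,\Omega\rangle
=\int_Xf(x)\sum_{s\in S}f_{i,s}(\sigma^g(x))\rho_{s-g}(x)\,d\mu_0(x).
\]
Therefore we can choose $x\in X_H$ at which the countably many equations
\[
\rho_0(x)=1,\quad \rho_{g+h}(x)=z^h\rho_g(x),\quad
\sum_{s\in S}f_{i,s}(\sigma^g(x))\rho_{s-g}(x)=0
\]
hold for all $g\in\Gamma$, $h\in H$ and $i$. The function $\xi(g+H)=z^g\rho_{-g}(x)$ is well defined and has the required properties.
\end{proof}

Nothing is asserted about the growth of $\xi$, and nothing will be needed.

Let $Q=\Gamma/H$. We give $Q$ the word metric defined by the images of the standard generators, and denote by $Q_r$ the closed ball of radius $r$ around $0$. The image of $S$ is $Q_w$. If $|Q|\leq w$ then $Q_w=Q$, and otherwise $|Q_w|>w$.

\begin{definition}
A {\em window} in $Q$ is a pair $(R,\Sigma)$ of non-empty finite subsets of $Q$ with $R\subset\Sigma+Q_w$. We denote by $\nu(R,\Sigma)$ the number of connected components of the graph on $R\cap\Sigma$ in which two points are joined when their distance is at most $w$.
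\end{definition}

The set $R$ will index equations, and $\Sigma$ will index non-zero unknowns.

\begin{lemma}\label{window}
Suppose $|Q|>w$, and let $T$ be a subset of $Q$ containing $0$. Then there is a window $(R,\Sigma)$ such that $\Sigma=T\cap(R+Q_w)$ and
\[
|R|>w,\qquad |\Sigma|\leq\tfrac54|R|,\qquad \nu(R,\Sigma)\leq\tfrac12|R|.
\]
\end{lemma}

\begin{proof}
Set $R_r=(T+Q_w)\cap Q_r$. Since $|R_r|\leq(2r+1)^k$, there is $r\in\{w,2w,\ldots\}$ with $|R_{r+w}|\leq\frac54|R_r|$. Set $R=R_r$ and $\Sigma=T\cap(R+Q_w)$. Then $(R,\Sigma)$ is a window, and we have $Q_w\subset R$ and $\Sigma\subset R_{r+w}$. This gives the first two inequalities.

Choose one point from each component of $R\cap\Sigma$. Each chosen point lies in $T\cap Q_r$. It has a neighbor at distance one in $Q_r$, and this neighbor belongs to $R$. The chosen points are at distance at least $3$ from each other, so we have found $2\nu(R,\Sigma)$ distinct points of $R$.
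\end{proof}

To treat the two ranks together, we fix $\theta\in\{0,1\}$ and consider elements of the form $b+\theta b^*$. For $b=\sum_{s\in S}f_su^s$ we have $b^*=\sum_{s\in S}(\overline{f_s}\circ\sigma^s)u^{-s}$. Hence the left hand side of the equation in Proposition \ref{solution} for $b+\theta b^*$ is
\[
L(c,z,\xi)(q)=\sum_{s\in S}c_{q,s}z^s\xi(q-s)
+\theta\sum_{s\in S}\overline{c_{q+s,s}}\,z^{-s}\xi(q+s),
\]
where $c_{q,s}=f_s(\sigma^q(x))$. For $q\in R$, this expression involves only the values of $c$ and $\xi$ over the finite set $D=R+Q_w$.

\begin{definition}
For a window $(R,\Sigma)$, set $D=R+Q_w$ and $V=(\C^{D\times S})^m$, regarded as a real vector space. We denote by $Z(R,\Sigma)$ the closure of the set of those $(c^1,\ldots,c^m)\in V$ for which there exist $z\in\T^k$ and a function $\xi\colon Q\to\C$ with support exactly $\Sigma$ such that $L(c^i,z,\xi)$ vanishes on $R$ for every $i$.
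\end{definition}

\begin{proposition}\label{codim}
The set $Z(R,\Sigma)$ is semialgebraic, and its codimension in $V$ is at least
\[
\kappa(R,\Sigma)=m\big(2|R|-\theta\nu(R,\Sigma)\big)-2(|\Sigma|-1)-k.
\]
\end{proposition}

\begin{proof}
Fix $z$, and fix $\xi$ with support $\Sigma$. We first show that the real linear map
\[
\C^{D\times S}\ni c\mapsto L(c,z,\xi)|_R\in\C^R
\]
has rank at least $2|R|-\theta\nu(R,\Sigma)$. When $\theta=0$, its coordinates are complex linear functionals in disjoint sets of variables. None of them is zero because $R\subset\Sigma+Q_w$, so the map is surjective.

Let $\theta=1$, and let $\lambda\in\C^R$ be orthogonal to the image for the real inner product. Extend $\lambda$ by zero to $Q$. Varying the single entry $c_{q,s}$, we get
\begin{equation}\label{annih}
\overline{\lambda(q)}\,\xi(q')+\overline{\xi(q)}\,\lambda(q')=0
\qquad(q\in R,\ q'\in q+Q_w).
\end{equation}
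For $q\in R\setminus\Sigma$ we can take $q'\in\Sigma$, and obtain $\lambda(q)=0$. For $q\in R\cap\Sigma$ we take $q'=q$, and obtain $\lambda(q)=\sqrt{-1}\,t_q\xi(q)$ with $t_q\in\R$. Now \eqref{annih} shows that $t_q$ is constant on each component of $R\cap\Sigma$. Hence the orthogonal complement of the image has dimension at most $\nu(R,\Sigma)$, as claimed.

Since $L$ is complex linear in $\xi$, we may normalize $\xi$ to be $1$ at a fixed point of $\Sigma$. The pairs $(z,\xi)$ then form a semialgebraic set of dimension $k+2(|\Sigma|-1)$. The solutions $(c^1,\ldots,c^m,z,\xi)$ form a semialgebraic set whose fiber over each pair has codimension at least $m(2|R|-\theta\nu(R,\Sigma))$ in $V$. Its dimension is therefore at most $\dim V-\kappa(R,\Sigma)$. Projecting to $V$ and taking the closure preserve semialgebraicity and do not increase the dimension.
\end{proof}

\section{The upper bounds}

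In this section, we show that a generic tuple avoids all of the relevant sets $Z(R,\Sigma)$ at once. We use general position in the following standard form.

\begin{lemma}\label{genpos}
Let $K$ be a compact metrizable space, and $Z$ be a closed semialgebraic subset of a real vector space $V$ whose codimension is greater than $\dim K$. Then the maps whose images miss $Z$ form a dense open subset of $C(K,V)$.
\end{lemma}

\begin{proof}
Openness is clear. Using a partition of unity for a fine cover of order at most $\dim K+1$, we approximate a given map by a map $f$ whose image lies in a finite union $\Delta$ of affine simplices of dimension at most $\dim K$. The semialgebraic set $Z-\Delta$ has dimension less than $\dim V$. So there are arbitrarily small vectors $v\notin Z-\Delta$, and $f+v$ misses $Z$.
\end{proof}

\begin{theorem}\label{upper}
For any action $\sigma$ of $\Z^k$ on a finite-dimensional compact metrizable space $X$, we have
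\begin{align*}
s(\sigma)&\leq\sr(C(X)\rtimes\Z^k)\leq\max\{2,s(\sigma)\},\\
r(\sigma)&\leq\RR(C(X)\rtimes\Z^k)\leq\max\{1,r(\sigma)\}.
\end{align*}
\end{theorem}

\begin{proof}
The lower bounds are Proposition \ref{lower}. For the stable rank we set $\theta=0$ and $m=\max\{2,s(\sigma)\}$. For the real rank we set $\theta=1$ and $m=\max\{1,r(\sigma)\}+1$. In both cases $m\geq2$.

Take $w\geq2(d+k)$, and let $E$ be the Banach space of families $f=(f_{i,s})$ in $C(X)$ indexed by $1\leq i\leq m$ and $s\in S$. For $f\in E$, set $b_i=\sum_sf_{i,s}u^s$ and $a_i=b_i+\theta b_i^*$. Since $w$ can be arbitrarily large, it suffices to prove that $(a_1,\ldots,a_m)$ is unimodular for a dense set of $f\in E$.

For each subgroup $H$ and each window $(R,\Sigma)$ in $Q=\Gamma/H$, set $D=R+Q_w$ and choose a countable cover of $X(H,D)$ as in Lemma \ref{cover}. For a member $K$ of this cover, consider the bounded linear map $E\to C(K,V)$ which sends $f$ to
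\[
f^K\colon x\mapsto\big(f_{i,s}(\sigma^q(x))\big)_{1\leq i\leq m,\ q\in D,\ s\in S}.
\]
The sets $\sigma^q(K)$ are disjoint, so this map is surjective by Tietze's theorem, and hence open. By Proposition \ref{codim} and Lemma \ref{genpos}, the set
\[
\{f\in E\mid f^K(K)\cap Z(R,\Sigma)=\emptyset\}
\]
is open and dense whenever $\dim K<\kappa(R,\Sigma)$. There are only countably many such quadruples $(H,R,\Sigma,K)$. By Baire's theorem, the intersection $E_0$ of the corresponding sets is dense.

Take $f\in E_0$, and assume that $(a_1,\ldots,a_m)$ is not unimodular. Let $H,x,z,\xi$ be as in Proposition \ref{solution}, and let $T\subset Q=\Gamma/H$ be the support of $\xi$. We will find a window with
\begin{equation}\label{good}
\Sigma=T\cap(R+Q_w),\qquad \dim X(H,R+Q_w)<\kappa(R,\Sigma).
\end{equation}

\step{{\em Case 1}, $|Q|=p\leq w$.}
Take $R=Q$ and $\Sigma=T$. Then $\nu(R,\Sigma)=1$ and $X(H,Q)\subset X_p$. We have
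\[
\kappa(R,\Sigma)\geq m(2p-\theta)-2p+2-k.
\]
The right hand side is $2(m-1)p+2-k$ for $\theta=0$, and $(m-1)(2p-1)+1-k$ for $\theta=1$. It exceeds $\dim X_p$ by \eqref{ineq}.

\step{{\em Case 2}, $|Q|>w$, possibly infinite.}
Take the window given by Lemma \ref{window}. Since $m\geq2$, we have
\[
\kappa(R,\Sigma)\geq3|R|-\tfrac52|R|-k>\tfrac12w-k\geq d.
\]

Thus \eqref{good} holds in both cases. Let $K$ be a member of the chosen cover which contains $x$. By the first condition in \eqref{good}, the function equal to $\xi$ on $\Sigma$ and to zero elsewhere satisfies all the equations indexed by $R$. Hence $f^K(x)\in Z(R,\Sigma)$. By the second condition, this contradicts $f\in E_0$.
\end{proof}

\section{$K_1$-liftability and stable rank one}

Theorem \ref{upper} does not distinguish stable rank one from stable rank two. In this section, we prepare a criterion which does. Crossed products play no role here.

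\begin{definition}
A $C^*$-algebra $B$ is {\em $K_1$-liftable} if $K_1(B)\to K_1(B/J)$ is surjective for every ideal $J$ of $B$.
\end{definition}

Equivalently, $K_0(J)\to K_0(B)$ is injective for every $J$. The first form shows that the property passes to quotients, and the second that it passes to ideals. It is invariant under stable isomorphism. It also passes from $B$ to $B^+$, because a quotient of $B^+$ is either a quotient of $B$ or of the form $(B/J)^+$.

Stable rank one passes to ideals, quotients and inductive limits, and is invariant under stable isomorphism \cite{Ri}. We also need the following result.

\begin{proposition}[{\cite[Proposition 4]{LR}, \cite{Ni}}]\label{ext}
Let $J$ be an ideal of $B$ such that $J$ and $B/J$ have stable rank one. Then $\sr(B)=1$ if and only if $K_1(B)\to K_1(B/J)$ is surjective.
\end{proposition}

In particular, algebras of stable rank one are $K_1$-liftable.

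\begin{lemma}\label{typeI}
A separable $K_1$-liftable $C^*$-algebra $B$ of type I has stable rank one.
\end{lemma}

\begin{proof}
Let $J$ be maximal among the ideals of stable rank one, and assume $J\neq B$. Then $B/J$ has a non-zero commutative hereditary subalgebra $C_0(Y)$. It is stably isomorphic to the ideal $J'/J$ which it generates. Hence $C(Y^+)$ is $K_1$-liftable, where $Y^+$ is the one-point compactification.

Let $F\subset Y^+$ be closed and $f\colon F\to\T$ be continuous. Lifting the $K_1$-class of $f$ and taking determinants, we see that $f$ is homotopic to the restriction of a map $Y^+\to\T$. So $f$ itself extends to $Y^+$. This shows $\dim Y^+\leq1$, and hence $\sr(J'/J)=1$. Proposition \ref{ext} gives $\sr(J')=1$, which contradicts the maximality of $J$.
\end{proof}

Recall from \cite{Ph1} that a {\em recursive subhomogeneous algebra of dimension at most $d$} is obtained from the zero algebra by finitely many pullbacks of the form
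\begin{equation}\label{pullback}
C=C'\oplus_{C(Y_0,\M_n)}C(Y,\M_n).
\end{equation}
Here $Y$ is a compact space with $\dim Y\leq d$, which we take to be metrizable, $Y_0\subset Y$ is closed and possibly empty, and the map $C'\to C(Y_0,\M_n)$ is unital.

We will use Michael's selection theorem \cite[Theorem 1.2]{Mi} in the following form. Let $Y$ be as above, and $\Psi$ be a lower semicontinuous map from $Y$ to the non-empty closed subsets of a complete metric space. Suppose that each $\Psi(y)$ is $d$-connected, and that in each $\Psi(y)$ all open balls of radius at most $1$ are contractible. (The last condition makes the family equi-$LC^d$.) Then $\Psi$ has a continuous selection.

\begin{lemma}\label{select}
Let $C$ be a recursive subhomogeneous algebra of dimension at most $d$. Let $c\in C$ and $\delta>0$. Suppose that each irreducible representation $\pi$ of $C$ satisfies at least one of the following:
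\begin{enumerate}
\item $\pi(c)$ has at least $d+2$ singular values less than $\delta$, counted with multiplicity,
\item $\re\pi(c)$ is positive definite.
\end{enumerate}
Then the distance from $c$ to the invertible elements is at most $2\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal P_n$ be the group of continuous paths $\gamma\colon[0,1]\to U(n)$ with $\gamma(0)=1$, equipped with the supremum metric. For $b\in\M_n$, let $\ell(b)$ be the number of singular values less than $\delta$, and $p(b)$ be the spectral projection of $|b|$ for $[\delta,\infty)$. Set
\[
\Phi(b)=\{\gamma\in\mathcal P_n\mid \gamma(1)|b|p(b)=bp(b)\}.
\]
This is a coset of the closed subgroup of paths ending in the unitary group $U(\ell(b))$ of the kernel of $p(b)$. That subgroup is the homotopy fiber of $U(\ell(b))\to U(n)$. Since $U(n)/U(\ell)$ is $2\ell$-connected, $\Phi(b)$ is $d$-connected when $\ell(b)\geq d+2$. A ball of radius at most $1$ around the unit of the subgroup is contracted by $\gamma\mapsto\exp(t\log\gamma)$. The metric is invariant, so all such balls in $\Phi(b)$ are contractible.

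We check that $\Phi$ is lower semicontinuous. Take $\gamma\in\Phi(b_0)$, and choose $0<\delta'<\delta$ so that $b_0$ has no singular value in $[\delta',\delta)$. For $b$ near $b_0$, the spectral projection $p'(b)$ of $|b|$ for $(\delta',\infty)$ depends continuously on $b$ and dominates $p(b)$. The partial isometries $\alpha=\gamma(1)p'(b)$ and $\beta=b|b|^{-1}p'(b)$ have the same initial projection, depend continuously on $b$, and coincide at $b_0$. Let $g(b)$ be the unitary part of
\[
\beta\alpha^*+(1-\beta\beta^*)(1-\alpha\alpha^*).
\]
Then $g(b)\alpha=\beta$, and $g(b)\to1$ as $b\to b_0$. Hence the paths $t\mapsto\exp(t\log g(b))\gamma(t)$ belong to $\Phi(b)$ and converge to $\gamma$.

Suppose that $\re b$ is positive definite. Then $b=v|b|$ is invertible, and $-1$ is not an eigenvalue of $v$, since $v\zeta=-\zeta$ implies $\langle b\zeta,\zeta\rangle=-\langle|b|\zeta,\zeta\rangle$. So $\gamma_b(t)=\exp(t\log v)$ defines an element of $\Phi(b)$ which depends continuously on $b$.

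We now construct a path $\gamma$ of unitaries in $C$ such that every unital finite-dimensional representation $\pi$ satisfies
\begin{equation}\label{path}
\pi\circ\gamma\in\Phi(\pi(c)),\quad\text{and}\quad
\pi\circ\gamma=\gamma_{\pi(c)}\ \text{ if }\ \ell(\pi(c))<d+2.
\end{equation}
If $\ell(\pi(c))<d+2$, then every irreducible summand of $\pi$ satisfies (ii), so $\gamma_{\pi(c)}$ is defined. Moreover \eqref{path} holds for $\pi$ as soon as it holds for the irreducible summands.

We argue by induction on the number of pullbacks. Write $C$ as in \eqref{pullback}. The hypothesis passes to the quotient $C'$, so we have a path for $C'$. It gives a continuous selection of $y\mapsto\Phi(c(y))$ on $Y_0$. On the closed set $Y_1=\{y\in Y\mid\ell(c(y))<d+2\}$ we have the continuous selection $y\mapsto\gamma_{c(y)}$. The two selections agree on $Y_0\cap Y_1$ by \eqref{path} for $C'$. Let $\Psi(y)$ be the singleton so prescribed for $y\in Y_0\cup Y_1$, and let $\Psi(y)=\Phi(c(y))$ elsewhere. Then $\Psi$ satisfies the assumptions of Michael's theorem. A selection of $\Psi$, together with the path for $C'$, is the required path for $C$.

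The unitary $v=\gamma(1)$ satisfies $\|c-v|c|\|\leq2\delta$, because this holds in every irreducible representation. Finally $v(|c|+\eta)$ is invertible for every $\eta>0$.
\end{proof}

\begin{lemma}\label{schur}
Let $B$ be unital, $a\in B$ and $t\leq1/2$. If $a\oplus1_{N-1}$ is within $t$ of an invertible element of $\M_N(B)$, then $a$ is within $2t$ of an invertible element of $B$.
\end{lemma}

\begin{proof}
Write the invertible element as a $2\times2$ block matrix $(g_{ij})$. The block $g_{22}$ is invertible with $\|g_{22}^{-1}\|\leq2$. The Schur complement $g_{11}-g_{12}g_{22}^{-1}g_{21}$ is invertible and lies within $t+2t^2$ of $a$.
\end{proof}

\begin{theorem}\label{ASH}
Let $B$ be the closure of an increasing sequence of unital subalgebras $B_j$, each of which is a separable recursive subhomogeneous algebra of dimension at most $d$. Then $\sr(B)=1$ if and only if $B$ is $K_1$-liftable.
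\end{theorem}

\begin{proof}
Only sufficiency needs a proof. Elements of the identity component of the invertible group always lift from a quotient. Hence $K_1$-liftability implies that, for an invertible element $b$ of a quotient of $B$, some $b\oplus1_{N-1}$ lifts to an invertible element of $\M_N(B)$. If $b$ is unitary, the lift can be chosen unitary. Note also that left invertible elements of a quotient of $B$ are invertible, because the quotient is an inductive limit of subhomogeneous algebras.

Take $a\in B$ and $0<\delta<1/14$, and set $e=(\delta-|a|)_+$. Let $I$ be the ideal generated by $e$. Let $J\subset I$ be the ideal generated by the values on $\overline{eBe}$ of the standard polynomial of degree $2d+2$. By the Amitsur--Levitzki theorem, this polynomial vanishes on $\M_{d+1}$ but not on $\M_{d+2}$. Hence every representation $\pi$ of $B$ satisfies
\begin{equation}\label{rank}
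\rank\pi(e)\leq d+1\ \Longrightarrow\ \pi(J)=0.
\end{equation}
For irreducible $\pi$ the converse also holds, because $\overline{eBe}$ acts irreducibly on the closure of the range of $\pi(e)$ when this is non-zero.

\step{{\em Step 1}, perturbation modulo $J$.}
In each irreducible representation of $B/J$, the image of $e$ has finite rank. So $I/J$ is liminal, and $\sr(I/J)=1$ by Lemma \ref{typeI}. Modulo $I$ we have $|a|\geq\delta$, so $a$ is invertible there. Choose an invertible $g\in\M_N(B)$ with $g^{-1}(a\oplus1_{N-1})\in1+\M_N(I)$. Since $\M_N(I/J)$ has stable rank one, the image of $a\oplus1_{N-1}$ in $\M_N(B/J)$ is a limit of invertible elements. By Lemma \ref{schur}, there is $a'\in B$ which is invertible modulo $J$ and satisfies $\|a'-a\|<\delta$.

\step{{\em Step 2}, perturbation in $B$.}
For a possibly different $N$, lift the unitary part of $a'\oplus1_{N-1}$ modulo $J$ to a unitary $v\in\M_N(B)$. Set $c=v^*(a'\oplus1_{N-1})$. Then $c$ is positive and invertible modulo $J$. Choose $c_j\in\M_N(B_j)$ converging to $c$. We claim that for all large $j$ the element $c_j$ satisfies the hypothesis of Lemma \ref{select}, with $3\delta$ in place of $\delta$.

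Otherwise, for infinitely many $j$ there is an irreducible representation $\pi_j$ of $B_j$ for which $\pi_j(c_j)$ violates both (i) and (ii). Here we use the same letter for a representation and its matrix amplification. Taking the ultraproduct of the Hilbert spaces along a free ultrafilter on these $j$, we get a unital representation $\pi$ of $B$ in which $\pi(c)$ is given by the sequence $(\pi_j(c_j))_j$.

Since (ii) fails, there is a unit vector $\zeta$ with $\re\langle\pi(c)\zeta,\zeta\rangle\leq0$. Hence $\pi(J)\neq0$, and $\rank\pi(e)\geq d+2$ by \eqref{rank}. On the range of $\pi(e)$, the operator $\pi(a)$ has norm at most $\delta$. So $\pi(c)$ has norm at most $2\delta$ on some subspace of dimension $d+2$. Represent an orthonormal basis of this subspace by sequences of vectors. For $j$ in a set belonging to the ultrafilter, these vectors span a subspace of dimension $d+2$ on which $\pi_j(c_j)$ has norm less than $3\delta$. By the min-max principle $\pi_j(c_j)$ satisfies (i), which is a contradiction.

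Lemma \ref{select} now shows that the distance from $c$ to the invertible elements is at most $6\delta$. So $a'\oplus1_{N-1}$ is within $7\delta$ of an invertible element. By Lemma \ref{schur}, $a$ is within $15\delta$ of an invertible element of $B$. Since $\delta$ was arbitrary, $\sr(B)=1$.
\end{proof}

\section{The rank formulae}

In this section, $\sigma$ is a homeomorphism of a non-empty compact metrizable space $X$ with $d=\dim X<\infty$. A subset $Y$ is {\em invariant} if $\sigma(Y)=Y$. For a closed invariant set $Y$, we write $A(Y)=C(Y)\rtimes\Z$.

\begin{definition}
We say that $\sigma$ has the {\em extension property} if $K_1(A(X))\to K_1(A(Y))$ is surjective for every closed invariant subset $Y$ of $X$.
\end{definition}

This property passes to the restrictions of $\sigma$ to closed invariant subsets. The next lemma is the index obstruction familiar from the zero-dimensional case \cite{Po,BNS}.

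\begin{lemma}\label{separate}
If $\sigma$ has the extension property, then any two distinct minimal sets $M_0$ and $M_1$ are separated by a clopen invariant set.
\end{lemma}

\begin{proof}
Consider the unitary $(1,u)$ in $A(M_0\cup M_1)=A(M_0)\oplus A(M_1)$. The boundary map of the Pimsner--Voiculescu sequence \cite{PV} sends its class to $\pm[1_{M_1}]$. Lift the class to $K_1(A(X))$. By naturality, the boundary of the lift is an invariant element of $K_0(C(X))$ which restricts to $\pm[1_{M_1}]$. Its rank is a continuous invariant function $X\to\Z$, equal to $0$ on $M_0$ and to $\pm1$ on $M_1$.
\end{proof}

\begin{lemma}\label{cut}
Suppose that $X$ has a unique minimal set $M$. Then the algebra $(C_0(X\setminus M)\rtimes\Z)^+$ satisfies the assumption of Theorem \ref{ASH}.
\end{lemma}

\begin{proof}
Fix a metric, and let $O$ be the set of points at distance greater than $1/j$ from $M$. The lengths of the orbit segments contained in $O$ are bounded. Indeed, otherwise $\overline{O}$ would contain a whole orbit, and hence a minimal set different from $M$.

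For $s\in\Z$, let $O_s$ be the open set of those $x$ with $\sigma^{-t}(x)\in O$ for all $t$ between $0$ and $s$ inclusive. Only finitely many $O_s$ are non-empty, and
\[
C_j=\sum_{s\in\Z}C_0(O_s)u^s
\]
is a closed $*$-subalgebra. The algebras $C_j$ increase with $j$, and their union is dense in $C_0(X\setminus M)\rtimes\Z$.

Each point of $O$ lies in a unique maximal orbit segment in $O$. Let $W_n$ be the open set of points for which this segment has at least $n$ points. Let $Z_n$ be the locally closed set of first points of the maximal segments with exactly $n$ points. Then $W_n\setminus W_{n+1}$ is the disjoint union of its relatively open subsets $\sigma^t(Z_n)$ $(0\leq t<n)$. The elements of $C_j$ whose coefficients vanish outside $W_n$ form an ideal $C_j^{(n)}$, and restriction of coefficients gives
\[
C_j^{(n)}/C_j^{(n+1)}\cong C_0(Z_n)\otimes\M_n.
\]
Thus the irreducible representations of $C_j^+$ have bounded dimension. The space of those of dimension $n$ is $Z_n$ for $n\geq2$, and is $Z_1^+$ for $n=1$. All these spaces have dimension at most $d$. By \cite[Theorem 2.16]{Ph1}, a separable unital $C^*$-algebra with these properties is a recursive subhomogeneous algebra of dimension at most $d$.
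\end{proof}

\begin{proposition}\label{one}
We have $\sr(A(X))=1$ if and only if $\sigma$ has the extension property.
\end{proposition}

\begin{proof}
Necessity follows from Proposition \ref{ext}. Suppose that $\sigma$ has the extension property.

First assume that $X$ has a unique minimal set $M$, and set $I=C_0(X\setminus M)\rtimes\Z$. The action on $X\setminus M$ is free, so every ideal $J$ of $I$ has the form $C_0(X\setminus Y)\rtimes\Z$ for a closed invariant set $Y\supset M$ (see \cite{Si}). By the extension property $K_0(J)\to K_0(A(X))$ is injective, and hence so is $K_0(J)\to K_0(I)$. Thus $I$ and $I^+$ are $K_1$-liftable. Lemma \ref{cut} and Theorem \ref{ASH} give $\sr(I)=1$.

The quotient $A(M)$ also has stable rank one. This follows from \eqref{homog} when $M$ is finite, and is the theorem of \cite{AL} on minimal homeomorphisms when $M$ is infinite. Proposition \ref{ext} now gives $\sr(A(X))=1$.

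In general, for $x\in X$ let $F_x$ be the intersection of all clopen invariant sets containing $x$. By Lemma \ref{separate}, $F_x$ has a unique minimal set. So $\sr(A(F_x))=1$ by the above. Take $a\in A(X)$ and $\delta>0$. The algebra $A(F_x)$ is the inductive limit, under restriction, of the algebras $A(W)$ over the clopen invariant sets $W\ni x$. Hence for one such $W$, the image of $a$ in $A(W)$ is within $\delta$ of an invertible element. Finitely many of these sets cover $X$, and by taking differences we may assume that they are disjoint. Then $A(X)$ is the direct sum of the corresponding algebras $A(W)$, so $a$ is within $\delta$ of an invertible element.
\end{proof}

We can now prove the two formulae announced in the introduction.

\begin{theorem}\label{main}
Let $\sigma$ be a homeomorphism of a finite-dimensional compact metrizable space $X$. If $\sigma$ has the extension property, then $C(X)\rtimes_\sigma\Z$ has stable rank one. Otherwise we have
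\[
\sr(C(X)\rtimes_\sigma\Z)
=\max\bigg\{2,\ 1+\max_{p\geq1}
\bigg\lceil\frac{\dim\Fix(\sigma^p)}{2p}\bigg\rceil\bigg\}.
\]
\end{theorem}

\begin{proof}
The first assertion is in Proposition \ref{one}. If the extension property fails, the same proposition and Theorem \ref{upper} show that the stable rank is $\max\{2,s(\sigma)\}$. For $k=1$ we have $s(\sigma)=1+\max_p\lceil\dim X_p/2p\rceil$. By Lemma \ref{cover} and the countable sum theorem,
\begin{equation}\label{fix}
\dim\Fix(\sigma^p)=\max\{\dim X_q\mid q\text{ divides }p\}.
\end{equation}
Hence the maximum over $p$ is unchanged when $X_p$ is replaced by $\Fix(\sigma^p)$.
\end{proof}

\begin{theorem}\label{mainRR}
Let $\sigma$ and $X$ be as in Theorem \ref{main}. If $\sigma$ has a periodic point, then
\[
\RR(C(X)\rtimes_\sigma\Z)
=\max_{p\geq1}\bigg\lceil\frac{\dim\Fix(\sigma^p)+1}{2p-1}\bigg\rceil.
\]
Otherwise the real rank is at most one.
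\end{theorem}

\begin{proof}
By \eqref{fix}, the right hand side is $r(\sigma)$. It is at least $1$ when there is a periodic point, and is $0$ otherwise. Now apply Theorem \ref{upper}.
\end{proof}

By Lemma \ref{separate}, no computation of $K$-groups is needed in the following case.

\begin{corollary}\label{connected}
If $X$ is connected and has at least two minimal sets, then the stable rank is given by the displayed formula in Theorem \ref{main}.
\end{corollary}

We finish with two examples.

\begin{example}
Let $n\geq1$, $T\in GL_n(\Z)$ and $G=\Z^n\rtimes_T\Z$. Then $C^*(G)$ is the algebra of the dual automorphism $\sigma$ of $\T^n$, and $\dim\Fix(\sigma^p)$ is the nullity $n_p$ of $T^p-1$. Every torsion point of $\T^n$ is periodic, so Corollary \ref{connected} applies. We get
\[
\sr(C^*(G))=\max\Big\{2,\ 1+\max_p\Big\lceil\frac{n_p}{2p}\Big\rceil\Big\},
\qquad
\RR(C^*(G))=\max_p\Big\lceil\frac{n_p+1}{2p-1}\Big\rceil.
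\]
If no eigenvalue of $T$ is a root of unity, the two ranks are $2$ and $1$, however large $n$ is. For $T=-1$ they are $1+\lceil n/4\rceil$ and $\lceil(n+1)/3\rceil$.
\end{example}

\begin{example}
Let $X=\R^n\cup\{\infty\}$, and let $\sigma$ be a non-zero translation. The only minimal set is $\{\infty\}$, and $A(X)$ is an extension of $C(\T)$ by $C_0(\T\times\R^{n-1})\otimes\K$. Its index map vanishes because the generator of $C(\T)$ lifts to $u$. The ideal has stable rank one only for $n=1$. Hence $\sr(A(X))=1$ for $n=1$, and $\sr(A(X))=2$ for $n\geq2$ by Theorem \ref{main}. So the extension property cannot be replaced by a condition on periodic points and minimal sets alone.
\end{example}

\end{document}
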